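\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, hyperref, times}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Symplectomorphic rigid surfaces]{Rigid simply connected surfaces with the same canonical symplectic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct arbitrarily many simply connected complex surfaces with ample canonical bundle which are pairwise not deformation equivalent, but whose canonical symplectic structures are isomorphic. The surfaces are rigid and form a single Galois orbit. We also construct rational surface singularities with arbitrarily many smoothing components whose Milnor fibers carry the same genus-zero Lefschetz fibration.
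\end{abstract}

\maketitle

\section{Introduction}

A smoothing component of a normal surface singularity determines a Stein filling of the link, its Milnor fiber. In the same way, a deformation class of surfaces $S$ with ample canonical bundle determines a closed symplectic $4$-manifold. One takes any K\"ahler form in the class $c_1(K_S)$, and the result is called the \emph{canonical symplectic structure} \cite{cat}. In both settings one would like to know how much of the deformation theory can be recovered from the symplectic manifold.

For cyclic quotient singularities the two theories agree. The minimal fillings classified by Lisca \cite{l} correspond to the smoothing components, as he conjectured and N\'emethi and Popescu-Pampu \cite{npp} proved (see also \cite{ppsu}). Bhupal and Ozbagci \cite{bo} described each of these fillings as a genus-zero PALF (positive allowable Lefschetz fibration), obtained it from the minimal resolution by rational blowdowns, and asked what happens for other planar singularity links. It is now known that such links can have fillings which are not Milnor fibers \cite{ps}, and that a planar contact manifold can have infinitely many Stein fillings \cite{bay}. We are concerned with the opposite possibility, that different components give the same symplectic manifold.

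For closed surfaces, Manetti \cite{man} used degenerations with $\frac14(1,1)$ points to find diffeomorphic surfaces of general type which are not deformation equivalent, and Catanese \cite{cat} proved that they are canonically symplectomorphic. These surfaces are not simply connected. Catanese and Wajnryb \cite{cw} then found simply connected surfaces which are diffeomorphic and not deformation equivalent. This left the question of whether the canonical symplectic structure of a \emph{simply connected} surface determines its deformation class. It was studied for the surfaces of \cite{cw} in \cite{clw} and for Horikawa surfaces in \cite{aur}, and to our knowledge it has remained open.

We answer this question in the negative. For every number field of even degree $N\geq4$ we construct a surface over that field whose $N$ complex embeddings are simply connected, have ample canonical bundle, are pairwise not deformation equivalent, and are all canonically symplectomorphic (Theorem~\ref{main}). The surfaces are infinitesimally rigid. We know of no earlier simply connected rigid surfaces of general type; see \cite{bc} for a discussion of rigid surfaces. We also prove a local counterpart: a singularity with planar link can have arbitrarily many smoothing components which give the same PALF relative to the boundary (Theorem~\ref{local}).

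Abelian covers branched along line arrangements go back to Hirzebruch \cite{hir}. Encoding an equation by an arrangement is an idea of von Staudt and Mn\"ev, which Vakil \cite{vak} and Easton and Vakil \cite{ev} combined with abelian covers to study moduli of surfaces. Bent lines were used in \cite{rs, ps} to produce symplectic arrangements with no complex realization. Here we bend a line in order to travel between two isolated complex realizations, and we choose the cover so that it is both rigid and simply connected.

Background on complex surfaces can be found in \cite{bhpv} and on Lefschetz fibrations in \cite{gs}. A curve and its strict transform under a blowup are denoted by the same symbol, and characters of $(\Z/2)^3$ take values in $\{0,1\}$.

\section{Rigid surfaces as branched covers}\label{covers}

Fix a number field $\K$ of even degree $N\geq4$. Choose an algebraic integer generating $\K$ whose minimal polynomial $g(X)$ is congruent to $X^N$ modulo $2$; twice any integral generator will do. Put $R=10N$, let $m$ be an odd positive integer, and set
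$$f(t)=g\bigl(m(t+R)\bigr)=c_0t^N+c_1t^{N-1}+\cdots+c_N .$$
This polynomial is irreducible over $\Q$, and $f(1)$ is odd. Its roots $t_1,\dots,t_N$ lie in an open disk $U$ with center $-R$ and radius $O(1/m)$. We have $c_0=m^N$, and $c_k/c_0\to\binom Nk R^k$ as $m\to\infty$. Throughout, $m$ is sufficiently large in terms of $g$. In particular all the $c_k$ are positive.

\subsection{The line arrangement}

Define
$$q_k=c_0t^k+\cdots+c_k\quad(0\leq k\leq N-1),\qquad p_k=-tq_{k-1}\quad(1\leq k\leq N).$$
Both $p_k$ and $q_k$ have degree $k$, and
\begin{equation}\label{horner}
p_k+q_k=c_k\quad(1\leq k\leq N-1),\qquad p_N=c_N-f .
\end{equation}
Let $M_3$ be the least odd integer which is at least $3c_N/5$. Put $M_1=M_3-N/2-9$, and choose $M_2\in\{c_0,c_0+1\}$ with $M_2+N/2$ even. For large $m$ we have
$$2\leq M_2<M_1<M_3\leq M_1+M_2,\qquad 0<c_N-M_3\leq M_1,$$
and $c_k+N+50\leq M_3$ for all $k<N$. Consider the following subsets of $\Z[t]$:
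\begin{align*}
\cX_0&=\{0,\dots,M_1,c_N\}, & \cX&=\cX_0\cup\{p_1,\dots,p_{N-1}\}\cup\{p_1+i\mid 1\leq i\leq \tfrac N2+21\},\\
\cY_0&=\{0,\dots,M_2,M_3\}, & \cY&=\cY_0\cup\{q_1,\dots,q_{N-1}\}\cup\{q_1+j\mid 1\leq j\leq \tfrac N2+29\},\\
\cZ&=\{0,\dots,M_3,c_N\}.
\end{align*}

\begin{Def}
For $t\in U$, the arrangement $\cA_t\subset\PP^2$ consists of the line at infinity $L_\infty$, the line $\Lambda=\{x+ty=0\}$, and three pencils of parallel lines: the \emph{verticals} $x=p(t)$ for $p\in\cX$, the \emph{horizontals} $y=q(t)$ for $q\in\cY$, and the \emph{diagonals} $x+y=z$ for $z\in\cZ$. We write $V$ for the vertical $x=c_N$ and $\Delta$ for the diagonal $x+y=0$.
\end{Def}

Two of these lines coincide, or three of them meet in $\C^2$, exactly when $t$ is a zero of one of the polynomials
\begin{equation}\label{list}
p-p',\quad q-q',\quad p+q-z,\quad p+tq,\quad z-(1-t)q,\quad (1-t)p+tz,
\end{equation}
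where $p\neq p'$ are in $\cX$, $q\neq q'$ are in $\cY$, and $z\in\cZ$. Let $U^\circ$ be obtained from $U$ by deleting the zeros of all polynomials in \eqref{list} other than $0$ and $f$.

\begin{Lem}\label{points}
The roots of $f$ belong to $U^\circ$. For $t\in U^\circ$ the lines of $\cA_t$ are distinct and the origin lies on four of them. The other points of $\C^2$ lying on more than two lines are the following triple points.
\begin{enumerate}
\item The points $(i,j)\neq(0,0)$ with $i\in\cX_0$, $j\in\cY_0$ and $i+j\in\cZ$.
\item The points $(p_k,q_k)$ for $1\leq k\leq N-1$, and the points $(p_1+i,q_1+j)$ with $p_1+i\in\cX$ and $q_1+j\in\cY$.
\item The points $(p_k,q_{k-1})$ for $1\leq k\leq N-1$, and also for $k=N$ if $f(t)=0$.
\end{enumerate}
Each of them lies on a vertical and a horizontal. The third line is a diagonal other than $\Delta$ in cases (1) and (2), and is $\Lambda$ in case (3).
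\end{Lem}

\begin{proof}
A nonzero rational polynomial of degree less than $N$ does not vanish at a root of $f$. The polynomials of degree $N$ in \eqref{list} are
\begin{gather*}
p+tq_{N-1}=f+(p-c_N),\qquad z-(1-t)q_{N-1}=f+(z-c_N-q_{N-1}),\\
(1-t)p_{N-1}+tz=t\bigl(z-(1-t)q_{N-2}\bigr).
\end{gather*}
So the only nonzero polynomial in \eqref{list} which vanishes at a root of $f$ is $c_N+tq_{N-1}=f$. It remains to see which polynomials are identically zero. Comparing degrees and using \eqref{horner}, the identities $p+q=z$ give the origin and the points in (1) and (2). The identities $p+tq=0$ give the origin and the points in (3) with $k<N$. The last two kinds of polynomial vanish identically only when $q=z=0$ and $p=z=0$, respectively.
\end{proof}

The points in (1) force the integer lines to be evenly spaced. We use this fact twice, with different coefficients.

\begin{Lem}\label{grid}
Let $\xi,\eta,\zeta$ be maps from $\cX_0,\cY_0,\cZ$ to an abelian group such that $\xi(i)+\eta(j)=\zeta(i+j)$ at each point in Lemma~\ref{points}(1). Then there is an element $\gamma$ with
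$$\xi(i)=\xi(0)+i\gamma,\qquad\eta(j)=\eta(0)+j\gamma,\qquad\zeta(k)=\xi(0)+\eta(0)+k\gamma\quad(k\neq0).$$
\end{Lem}

\begin{proof}
Put $\gamma=\eta(1)-\eta(0)$. Comparing $(i+1,0)$ with $(i,1)$ gives the formula for $i\leq M_1$. Comparing $(1,j)$ with $(0,j+1)$ gives it for $j\leq M_2$. It follows for $k\leq M_3$ since $M_3\leq M_1+M_2$. The points $(0,M_3)$, $(c_N-M_3,M_3)$ and $(c_N,0)$, in this order, give the three remaining values.
\end{proof}

\subsection{The covers}\label{thecovers}

For $t\in U^\circ$, let $Y_t$ be the blowup of $\PP^2$ at the centers of the three pencils, at the origin, and at the points in Lemma~\ref{points}. Here we include the point $(p_N,q_{N-1})$ \emph{whether or not} $f(t)=0$. The exceptional curves are denoted by $E_1,E_2,E_3$ for the vertical, horizontal and diagonal pencils, by $E_0$ for the origin, and by $E_P$ for the remaining points $P$. Let $H$ be the class of a line and put $F_i=H-E_i$ for $i=1,2,3$. Let $n_i$ be the number of lines of $\cA_t$, other than $L_\infty$, in the $i$th pencil.

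Suppose now that $f(t)=0$, and write $Y=Y_t$. Let $D\subset Y$ be the union of $E_1,E_2,E_3$ and all the lines of $\cA_t$. It has simple normal crossings. Let $G=(\Z/2)^3$, with basis $a,b,e$. We give each affine line a \emph{type} in $G$, as follows.
\begin{center}
\begin{tabular}{l|c|c}
lines & type & number of lines\\ \hline
$x=p$ with $p\in\cX_0$, or $p=p_k$ and $k$ even & $a$ & $M_3-8$\\
the other verticals & $b+e$ & $N+21$\\
$y=q$ with $q\in\cY_0$, or $q=q_k$ and $k$ even & $b$ & $M_2+N/2+1$\\
the other horizontals & $a+e$ & $N+29$\\
the diagonals other than $\Delta$ & $a+b$ & $M_3+1$\\
$\Delta$ & $a+b+e$ & $1$\\
$\Lambda$ & $e$ & $1$
\end{tabular}
\end{center}
We call the first five types \emph{large}. The numbers in the last column belonging to large types are at least $21$ and differ from one another by at least $8$. The first four are odd and the fifth is even. Hence the types of the affine lines in each pencil add up to $a+b+e$.

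Give $L_\infty$ the type $a+b$. The types of all the lines then add up to zero, so sending each meridian to its type defines a surjection $H_1(\PP^2\setminus\cA_t)\to G$. The meridian of an exceptional curve is the sum of the meridians of the lines through the corresponding point. It maps to $e$ for $E_1,E_2,E_3$, which we take as the type of these curves. By Lemma~\ref{points} it maps to zero for $E_0$ and for every $E_P$; for $P=(p_N,q_{N-1})$ this uses that $N$ is even. We obtain a $G$-cover
$$\pi\colon S_t\to Y$$
branched exactly along $D$. Intersecting components of $D$ have different types, so $S=S_t$ is smooth. It is defined over $\Q(t)$, since it is the normalization of $Y$ in the field generated by the square roots of three products of linear forms over $\Q(t)$. Thus $S_{t_1},\dots,S_{t_N}$ are the complex embeddings of one surface over $\K$.

We recall the standard formulas for such covers \cite{par}. For a character $\chi$ of $G$, let $B_\chi$ be the sum of the components of $D$ on whose type $\chi$ is $1$, and let $L_\chi$ be the class with $2L_\chi=B_\chi$. Then
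$$K_S=\pi^*(K_Y+\tfrac12D),\qquad \pi_*\OO_S=\bigoplus_\chi\OO_Y(-L_\chi),\qquad(\pi_*T_S)^G=T_Y(-\log D).$$
If $C$ is a component of $D$ and $\widetilde C$ is its reduced preimage, then $\pi_*\OO_{\widetilde C}$ is the sum of the sheaves $\OO_C(-L_\chi)$ over those $\chi$ with $C\not\subset B_\chi$.

The curves over the exceptional curves and $L_\infty$ can be read off from the types. Over each $E_P$ there are two disjoint rational curves of square $-4$. Over $L_\infty$ there are two disjoint elliptic curves. The curves over $E_1,E_2,E_3$ have positive genus. Over $E_0$ there is a single elliptic curve, the $(\Z/2)^3$-cover of $\PP^1$ branched at $0,1,\infty,t$. It is isomorphic to the double cover branched at these points, which it covers by multiplication by $2$.

\subsection{The canonical class}

For any $t\in U^\circ$ define a rational class $A$ on $Y_t$ by
$$2A=\sum_{i=1}^3(n_i-2)F_i+2H-2E_0-\sum_PE_P .$$
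When $f(t)=0$ we have $K_Y=-\sum F_i+E_0+\sum E_P$ and $D=\sum n_iF_i+2H-4E_0-3\sum E_P$. So in that case $K_S=\pi^*A$.

\begin{Lem}\label{ample}
The class $A$ is ample for every $t\in U^\circ$. We have $A\cdot E_P=\frac12$ and $A\cdot E_0=A\cdot L_\infty=1$, and $A\cdot C>8$ for every other irreducible curve $C$.
\end{Lem}

\begin{proof}
The sum of the horizontals is $\Sigma=n_2F_2-E_0-\sum E_P$, and $\Delta=F_3-E_0$. Hence
\begin{equation}\label{decomp}
2A=\Sigma+\Delta+2E_2+(n_1-2)F_1+(n_3-3)F_3,\qquad F_1+F_3=H+L_\infty+E_2 .
\end{equation}
Note that $n_i\geq42$ for each $i$. The values on $E_P$, $E_0$ and $L_\infty$ are immediate, as are $2A\cdot E_i=n_i-2$ and $2A\cdot\Delta=n_1+n_2-4$. A horizontal $C$ contains at most $n_1$ of the blown-up points of $\C^2$, so $2A\cdot C\geq n_3-3$. For any other curve, \eqref{decomp} gives $2A\cdot C\geq39\,(F_1+F_3)\cdot C\geq 39\,H\cdot C\geq39$. Since $A$ is effective, it is ample by Nakai's criterion.
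\end{proof}

\begin{Lem}\label{distinct}
The surfaces $S_{t_1},\dots,S_{t_N}$ are pairwise non-isomorphic.
\end{Lem}

\begin{proof}
If a curve in $S_t$ maps to $C\subset Y$ with degree $d$, its canonical degree is $d\,A\cdot C$. This equals $2$ over $E_P$ and over $L_\infty$, and $8$ over $E_0$. By Lemma~\ref{ample}, the elliptic curve over $E_0$ is therefore the only irreducible curve of canonical degree $8$. So $S_t$ determines the set
$$\{t,\ 1-t,\ 1/t,\ 1/(1-t),\ t/(t-1),\ (t-1)/t\}.$$
Only the first of these numbers lies in $U$.
\end{proof}

\subsection{The fundamental group}

\begin{Lem}\label{simply}
If $f(t)=0$, then $S_t$ is simply connected.
\end{Lem}

\begin{proof}
Let $\Pi$ be the quotient of $\pi_1(Y\setminus D)$ by the normal subgroup generated by the squares of the meridians of the components of $D$. Then $\pi_1(S)$ is the kernel of the surjection $\Pi\to G$. We first show that $\Pi$ is abelian.

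Each of the functions $x$, $y$, $x+y$ defines a morphism $Y\setminus D\to\C$ whose general fiber is a punctured line. Every line of the corresponding pencil in $\cA_t$ passes through a blown-up point of $\C^2$, and the exceptional curve has multiplicity one in the fiber. Hence every fiber has a reduced point. By \cite[Lemma 1.5]{nori}, the fundamental group of a general fiber surjects onto $\pi_1(Y\setminus D)$.

Let $C$ be a vertical, horizontal or diagonal which does not pass through the origin. Take a nearby parallel line $C'$ as the general fiber. Its fundamental group is generated by loops which run parallel to $C$ until they reach a small ball around a double or triple point of $\cA_t$ on $C$, make a loop in this ball, and return. A fixed meridian of $C$ can be slid along the same path into the ball. The image in $\Pi$ of the local fundamental group is abelian. This is clear at a double point. At a triple point $P$ the image is generated by three involutions, and their product is the meridian of $E_P$, which is trivial. Hence the meridian of $C$ is central in $\Pi$.

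The relations at $(0,1)$ and $(1,0)$ now show that the meridians of $x=0$ and $y=0$ are central too. The fundamental group of a general diagonal is generated by meridians of verticals and horizontals and a single meridian of $\Lambda$. So $\Pi$ is abelian.

Write $\Pi$ additively; it has exponent $2$. Let $\alpha,\beta,\epsilon$ be the meridians of $x=0$, $y=0$ and $\Lambda$. By Lemma~\ref{grid} there is an element $\gamma$ such that the integer lines $x=i$, $y=j$ and $x+y=k\neq0$ have meridians $\alpha+i\gamma$, $\beta+j\gamma$ and $\alpha+\beta+k\gamma$. The relations at the origin and at the points in Lemma~\ref{points}(2) and (3) express the meridians of all other affine lines in terms of $\alpha,\beta,\gamma,\epsilon$. Now add the relations at the $2N-1$ points
\begin{equation}\label{stairs}
(p_1,q_0),\ (p_1,q_1),\ (p_2,q_1),\ (p_2,q_2),\ \dots,\ (p_N,q_{N-1}).
\end{equation}
The meridians of the lines $x=p_k$ and $y=q_k$ with $1\leq k\leq N-1$ cancel, and we are left with
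$$N(\alpha+\beta+\epsilon)+(c_0+\cdots+c_N)\gamma=0 .$$
Since $N$ is even and $f(1)$ is odd, $\gamma=0$. Thus $\Pi$ has at most eight elements, and $\Pi\to G$ is an isomorphism.
\end{proof}

\subsection{Rigidity}

We show that $H^1(S,T_S)=0$, one character of $G$ at a time. The trivial character is where the equation $f(t)=0$ enters.

\begin{Lem}\label{trivial}
$H^1(Y,T_Y(-\log D))=0$.
\end{Lem}

\begin{proof}
This space classifies the first-order deformations of $Y$ together with the components of $D$. Such a deformation of $Y$ is a blowup of $\PP^2$ at deformed points, and the lines deform to lines through these points. So we must show that a first-order deformation of $\cA_t$ which preserves the multiple points is projectively trivial.

After a projective transformation, $L_\infty$ and the centers of the pencils are constant. The displacements of the integer lines then satisfy the hypothesis of Lemma~\ref{grid}, and the same relation at the origin. After a translation and a dilation, all the integer lines are constant. Now $\Lambda$ has the equation $x+(t+\varepsilon\dot t)y=0$, where $\varepsilon^2=0$. Following the points in Lemma~\ref{points}(2) and (3), we see that the other lines are obtained by substituting $t+\varepsilon\dot t$ in the polynomials of $\cX$ and $\cY$. The last point of \eqref{stairs} gives $f(t+\varepsilon\dot t)=0$. As $t$ is a simple root, $\dot t=0$.
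\end{proof}

Fix a nontrivial character $\chi$, and write $B=B_\chi$ and $L=L_\chi$. Let $b_i$ be the number of affine lines of the $i$th pencil contained in $B$. The large types of any two pencils generate $G$. So we can choose two pencils, with indices $i$ and $j$, each having a large type on which $\chi$ is $1$. In particular $b_i,b_j\geq21$. Let $k$ be the third index.

\begin{Lem}\label{numerical}
\begin{enumerate}
\item $H^1(Y,\OO(2F_i-L))=H^1(Y,\OO(2F_j-L))=0$.
\item If $C$ is $E_i$, $E_j$ or an affine line of $\cA_t$, and $C\not\subset B$, then $L\cdot C\geq3$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) We have $L\cdot E_P\in\{0,1\}$ and $L\cdot E_0\in\{1,2\}$, with $L\cdot E_0=2$ only when $\chi(a)=\chi(b)=\chi(e)=1$. Contract all the $E_P$, and contract $E_0$ unless $L\cdot E_0=2$. Call the resulting surface $Y'$. Then $-L$ is the pullback of a class $-L'$ plus a reduced sum of contracted curves, so it is enough to prove the vanishing for $L'$ on $Y'$. Using $H=L_\infty+E_1+E_2+E_3$, we find
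$$2L'=\begin{cases}
\sum b_rF_r+\chi(a+b)L_\infty&\text{if }\chi(e)=0,\\
\sum b_rF_r+2H&\text{if }\chi(e)=1,\ \chi(a+b)=1,\\
\sum(b_r-1)F_r+4H&\text{if }\chi(e)=1,\ \chi(a)=\chi(b)=0,\\
\sum(b_r-1)F_r+4(H-E_0)&\text{if }\chi(e)=\chi(a)=\chi(b)=1 .
\end{cases}$$
In the last two cases all the $b_r$ are odd, hence at least $1$. The classes $F_r$, $H$ and $H-E_0$ are nef, and $F_i+F_j$ is big. So each of $L'-2F_i$ and $L'-2F_j$ is a nef and big class plus either $0$ or $\frac12L_\infty$. The Kawamata--Viehweg vanishing theorem applies.

(2) The number $2L\cdot C$ counts the points where $C$ crosses $B$. For $E_i$ and $E_j$ it is at least $21$. Let $C$ be an affine line of type $u$, so that $\chi(u)=0$. Choose a large type $v$ with $\chi(v)=1$ whose lines are not parallel to $C$. Then also $\chi(u+v)=1$. A triple point on $C$ lies on a line of type $v$ if and only if it lies on a line of type $u+v$, and the origin lies on at most one line of each type. If the lines of type $u+v$ are parallel to $C$, it follows that $C$ has at least $20$ double points with lines of type $v$. Otherwise the numbers of lines of types $v$ and $u+v$ differ by at least $8$, and $C$ has at least $7$ double points with lines of the more numerous type.
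\end{proof}

\begin{Lem}\label{rigid}
If $f(t)=0$, then $H^1(S_t,T_{S_t})=0$.
\end{Lem}

\begin{proof}
The invariant part vanishes by Lemma~\ref{trivial}. Let $\chi$, $i$, $j$, $k$ be as above. The pencils $F_i$ and $F_j$ define a birational morphism $Y\to Q=\PP^1\times\PP^1$, which contracts $E_0$, $E_k$, $L_\infty$ and all the $E_P$. Let $\rho\colon S\to Q$ be its composition with $\pi$, and let $\Xi$ be the union of the curves contracted by $\rho$. Consider the $G$-equivariant sequence
$$0\to T_S\to\rho^*T_Q\to\cN\to0 .$$
The $\chi$-part of $H^1(\rho^*T_Q)$ vanishes by Lemma~\ref{numerical}(1). So it suffices to show that a section $s$ in the $\chi$-part of $H^0(\cN)$ is zero.

Let $C$ be a component of $D$ which is not contracted in $Q$. It maps isomorphically to a curve $C'$ of square $0$ or $2$. At a general point of $\widetilde C$ the map $\rho$ has the form $(z,w)\mapsto(z,w^2)$. Hence the projection $\rho^*T_Q\to\rho^*N_{C'}|_{\widetilde C}$ factors through $\cN$, and is an isomorphism from $\cN$ at such a point. The $\chi$-part of $H^0(\rho^*N_{C'}|_{\widetilde C})$ is zero if $C\subset B$. Otherwise it is $H^0(C,N_{C'}(-L))$, which is zero by Lemma~\ref{numerical}(2). Thus $s$ is supported on $\Xi$ and a finite set. By Hartogs' theorem, it is supported on $\Xi$.

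Locally, $s$ is then represented by a meromorphic vector field on $S$ with poles only along $\Xi$. So $s$ is a section of $T_S(Z)/T_S=T_S(Z)|_Z$ for some effective divisor $Z$ supported on $\Xi$. We show by induction on $Z$ that this sheaf has no nonzero sections. Since $\Xi$ is negative definite, a nonzero $Z$ has a component $\Gamma$ with $Z\cdot\Gamma<0$. The bundle $T_S(Z)|_\Gamma$ is an extension of line bundles of degrees $\Gamma^2+Z\cdot\Gamma$ and $2-2g(\Gamma)+Z\cdot\Gamma$. Both degrees are negative: either $g(\Gamma)\geq1$, or $\Gamma$ is a $(-4)$-curve disjoint from the rest of $\Xi$, in which case $Z\cdot\Gamma\leq-4$. The exact sequence
$$0\to T_S(Z-\Gamma)|_{Z-\Gamma}\to T_S(Z)|_Z\to T_S(Z)|_\Gamma\to0$$
completes the induction.
\end{proof}

Collecting the results of this section gives

\begin{Thm}\label{surfaces}
The Galois conjugate surfaces $S_{t_1},\dots,S_{t_N}$ are simply connected and infinitesimally rigid, have ample canonical bundle, and are pairwise non-isomorphic.
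\end{Thm}

\section{Bent lines and taming forms}\label{bend}

When $t$ is not a root of $f$, the line $V$ misses the last point of \eqref{stairs}, and that triple point opens into a small triangle. In braid monodromy this is the lantern substitution. We restore the triple point by bending $V$, and then look for symplectic forms in the class $A$.

In this section we divide the coordinates $x,y$ by $c_0R^{N-1}$, and use a bar for constants which have been divided by the same number. Put
$$W=\{|x-R|\leq\tfrac14,\ |y-1|\leq\tfrac12\},\qquad\Omega=W\cap\{|y-1|\geq\tfrac14\}.$$

\begin{Lem}\label{position}
Let $t\in U$. The only lines of $\cA_t$ which meet $W$ are $V$, $\Lambda$ and $y=\bar q_{N-1}$, and only $V$ meets $\Omega$. The point $V\cap\Lambda$ lies in $W$, and $|\bar c_N-R|+|\bar f(t)|<\frac18$.
\end{Lem}

\begin{proof}
As $m\to\infty$ we have, uniformly for $t\in U$,
$$\bar q_k\to\tbinom{N-1}{k}R^{k-N+1},\qquad\bar c_N\to R,\qquad\bar f(t)\to0,\qquad\bar M_1,\bar M_3\to\tfrac35R .$$
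The limit of $\bar q_k$ is $1$ for $k=N-1$, and is at most $N/R=\frac1{10}$ for $k<N-1$. So the limit of $\bar p_k$ is at most $N$ for $k\leq N-1$. It follows that the verticals other than $V$ accumulate in $\{x\in[0,\frac35R]\}$. The horizontals other than $y=\bar q_{N-1}$ accumulate in $\{y\in[0,\frac1{10}]\cup\{\frac35R\}\}$, and the diagonals accumulate in $\{x+y\in[0,\frac35R]\cup\{R\}\}$. These sets miss $W$. Finally $\Lambda$ tends to the line $x=Ry$, which passes through $(R,1)$ and misses $\Omega$.
\end{proof}

Choose a smooth function $\beta(y)$ with values in $[0,1]$, equal to $1$ for $|y-1|\leq0.3$ and to $0$ for $|y-1|\geq0.4$. For $t\in U^\circ$ replace $V$ by the surface
$$V_t=\{x=\bar c_N-\bar f(t)\beta(y)\}.$$
It agrees with $V$ outside $W$, and with the line $x=\bar p_N$ in $W\setminus\Omega$. By Lemma~\ref{position} the new arrangement has the same intersection pattern as the arrangement $\cA_{t_1}$, and its multiple points are the points blown up in $Y_t$. Define $D_t\subset Y_t$ as before, with $V_t$ in place of $V$. When $f(t)=0$ nothing has changed.

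Choose also a smooth function $\psi(x)$, equal to $1$ for $|x-R|\leq\frac18$ and supported in $|x-R|<\frac14$. Let $J_t$ be the almost complex structure on $Y_t$ which is the given complex structure outside $\Omega$, and whose $(1,0)$-forms in $\Omega$ are spanned by
$$dy\quad\text{and}\quad dx+\mu\,d\bar y,\qquad\text{where }\mu=\psi(x)\,\bar f(t)\,\partial\beta/\partial\bar y .$$
(In $d\bar y$ and $\partial/\partial\bar y$ the bar is complex conjugation.) Near $V_t\cap\Omega$, the functions $x-\bar c_N+\bar f(t)\beta(y)$ and $y$ are $J_t$-holomorphic coordinates. So $J_t$ is integrable near $D_t$, and $D_t$ is a normal crossing divisor for $J_t$. All these data depend smoothly on $t$.

\begin{Lem}\label{tame}
For each $t\in U^\circ$, some closed form in the class $A$ tames $J_t$.
\end{Lem}

\begin{proof}
We first write
\begin{equation}\label{current}
2A=F_1+\tfrac12F_2+2Z,
\end{equation}
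where $Z$ is an effective $\Q$-divisor which misses $\Omega$ and contains every curve contracted by $(x,y)\colon Y_t\to\PP^1\times\PP^1$. To do this, start from \eqref{decomp} and replace one copy of $F_1+F_3$ by $F_2+L_\infty+2E_2$. Represent half of this $F_2$ by $(\Sigma+E_0+\sum E_P)/2n_2$. Keep one copy of $F_1$, and represent the remaining copies of $F_1$ and $F_3$ by the fibers $L_\infty+E_2+E_3$ and $L_\infty+E_1+E_2$. The resulting divisor misses $\Omega$ by Lemma~\ref{position}.

Let $\theta$ be the pullback of a product K\"ahler form $\sigma_1+\sigma_2$ on $\PP^1\times\PP^1$, with $[\theta]=\frac12F_1+\frac14F_2$. Let $s_1(x)$ and $s_2(y)$ be the densities of the two area forms. For a vector $v=(v_1,v_2)$ at a point of $\Omega$,
$$\theta(v,J_tv)\geq s_1\bigl(|v_1|^2-2|\mu||v_1||v_2|\bigr)+s_2|v_2|^2 .$$
So $\theta$ tames $J_t$ on $\Omega$ if $s_1|\mu|^2<s_2$ there. We arrange this by moving most of the area of $\sigma_1$ away from the disk $|x-R|\leq\frac14$.

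By Lemma~\ref{ample} there is a K\"ahler form $\omega_0$ on $Y_t$ in the class $A$. By \eqref{current} and the Poincar\'e--Lelong formula, there is a smooth function $\phi$ on $Y_t\setminus Z$ which tends to $-\infty$ along $Z$ and satisfies $\omega_0+dd^c\phi=\theta$. Let $\kappa$ be a smooth convex function which is constant near $-\infty$ and equals the identity on $[\min_\Omega\phi-1,\infty)$. Then
$$\omega=\omega_0+dd^c(\kappa\circ\phi)=(1-\kappa')\omega_0+\kappa'\theta+\kappa''\,d\phi\wedge d^c\phi$$
is a smooth form in the class $A$. It is K\"ahler, since $\theta$ is K\"ahler off $Z$, and it equals $\theta$ on $\Omega$. Hence it tames $J_t$.
\end{proof}

\section{Deformation classes and canonical symplectic structures}

We can now prove the main theorem of the paper.

\begin{Thm}\label{main}
Let $\K$ be a number field of even degree $N\geq4$. There is a smooth projective surface over $\K$ whose $N$ complex embeddings are simply connected, are infinitesimally rigid, have ample canonical bundle, and have the following properties.
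\begin{enumerate}
\item No two of them are deformation equivalent.
\item Their canonical symplectic structures are all symplectomorphic.
\end{enumerate}
\end{Thm}

The next lemma is a version, for taming forms, of the usual construction of a symplectic form on a branched cover (cf. \cite{aur2}).

\begin{Lem}\label{lift}
Let $(Y,J)$ be a closed almost complex $4$-manifold. Suppose that $J$ is integrable near a simple normal crossing divisor $D$. Let $\pi\colon S\to Y$ be a cover branched along $D$, which in holomorphic coordinates near the branch locus has the form $(z,w)\mapsto(z,w^2)$ or $(z,w)\mapsto(z^2,w^2)$. Let $\widetilde J$ be the lift of $J$. If a closed form $\omega$ tames $J$, then some closed form in the class $\pi^*[\omega]$ tames $\widetilde J$.
\end{Lem}

\begin{proof}
For each component $C$ of $D$ choose a function $r_C$ on $Y$ which is smooth and positive off $C$, and which near $C$ is locally the absolute value of a defining function of $C$ times a smooth positive function. Then $r_C\circ\pi$ is smooth. Consider the exact form $\tau=-d\bigl(\sum_C d(r_C\circ\pi)\circ\widetilde J\,\bigr)$.

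Let $v\neq0$ be a vector in the kernel of $d\pi$. A summand for which $r_C$ is smooth at the image point is locally pulled back from $Y$, so it vanishes on $(v,\widetilde Jv)$. The other summands come from functions of the form $|w|^2$ times a positive function, evaluated at $w=0$. They are nonnegative on $(v,\widetilde Jv)$, and at least one is positive. So $\tau(v,\widetilde Jv)>0$. On the other hand $\pi^*\omega(v,\widetilde Jv)\geq0$ for all $v$, with equality only on the kernel of $d\pi$. By compactness of the unit sphere bundle, $\pi^*\omega+\varepsilon\tau$ tames $\widetilde J$ for small $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the surfaces of Theorem~\ref{surfaces}. Deformation classes of minimal surfaces of general type are the connected components of Gieseker's moduli space, whose points are the isomorphism classes of canonical models \cite{gie, bhpv}. An infinitesimally rigid surface with ample canonical bundle is an isolated point of this space. Our surfaces are pairwise non-isomorphic, so (1) follows.

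For (2), join two roots $t_i$ and $t_j$ by a smooth path $t(s)$, $0\leq s\leq1$, in $U^\circ$. This is possible because $U^\circ$ is a disk with finitely many points removed. The pairs $(Y_{t(s)},D_{t(s)})$ of Section~\ref{bend} form a smooth, locally trivial family, in which every component of $D_{t(s)}$ keeps its name. So the types define a smooth family of $G$-covers of $Y_{t(s)}$, beginning with $S_{t_i}$ and ending with $S_{t_j}$. These covers carry the lifts $\widetilde J_s$ of $J_{t(s)}$. Trivialize the family. We obtain a path of almost complex structures $\widetilde J_s$ on a fixed closed manifold, joining the complex structures of $S_{t_i}$ and $S_{t_j}$. The class $\pi^*A$ is independent of $s$, and it is the canonical class at both ends.

By Lemmas~\ref{tame} and~\ref{lift}, each $\widetilde J_s$ is tamed by a closed form in the class $\pi^*A$. Taming is an open condition in $s$ and a convex condition on the form. A partition of unity on $[0,1]$ therefore gives a smooth path of closed forms $\omega_s$ in this class, with $\omega_s$ taming $\widetilde J_s$, such that $\omega_0$ and $\omega_1$ are prescribed K\"ahler forms in the canonical class. The forms $\omega_s$ are symplectic and cohomologous. By Moser's theorem, $\omega_0$ and $\omega_1$ are symplectomorphic.
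\end{proof}

\begin{Cor}
For every $n$ there is a closed simply connected symplectic $4$-manifold which is the canonical symplectic structure of $n$ surfaces of general type, no one of which is deformation equivalent to another or to the complex conjugate of another.
\end{Cor}

\begin{proof}
Take $\K$ totally real, of even degree at least $\max(n,4)$. Each of the surfaces in Theorem~\ref{main} is then defined over $\mathbb R$, and so is isomorphic to its own conjugate.
\end{proof}

The absolute Galois group of $\Q$ acts faithfully on the components of the moduli space of surfaces \cite{ev, bcg}. In \cite{bcg} this is detected by the fundamental group. It turns out that the action remains faithful where no symplectic invariant can detect it.

\begin{Cor}
For every nontrivial $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ there is a simply connected rigid surface of general type $S$ over $\overline\Q$ such that $S$ and $S^\sigma$ are canonically symplectomorphic but not deformation equivalent.
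\end{Cor}

\begin{proof}
Apply Theorem~\ref{main} to a Galois extension of even degree at least $4$ on which $\sigma$ acts nontrivially.
\end{proof}

\subsection{An example}

Take $\K=\Q(\sqrt[4]2)$ and $g=X^4-2$. Then $f=m^4(t+40)^4-2$, and its roots are $-40+i^k\sqrt[4]2/m$ for $k=0,1,2,3$. For every large odd $m$ we get four rigid simply connected surfaces with a single canonical symplectic structure. Two of them are defined over $\mathbb R$, and the other two are complex conjugates of each other.

\section{Smoothing components and Lefschetz fibrations}

In this section we return to singularities. The mechanism is again a cluster of roots, although no arithmetic is needed.

\begin{Thm}\label{local}
For every $N\geq2$ there is a rational surface singularity with reduced fundamental cycle which has $N$ distinct smoothing components with the following property. Their Milnor fibers carry genus-zero PALFs which fill the same open book and have Hurwitz equivalent monodromy factorizations. In particular, these Milnor fibers are deformation equivalent as Stein fillings.
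\end{Thm}

The Hurwitz equivalence involves no global conjugation, so the coincidence is not caused by a symmetry of the link.

\subsection{Pictures and their shapes}

By a \emph{picture} we mean a collection of polynomials $g_1,\dots,g_n$ of degree at most $N$, with distinct coefficients $a_j$ of $x^N$, whose graphs are pairwise transverse. Let $l_j$ be the number of points of the $j$th graph which lie on some other graph, and assume $l_j>N$. Let $C$ be the germ at the origin of the union of the curves $y=a_jx^N$. Blow up $l_j$ times along the $j$th branch, the first $N$ blowups being common to all branches. Then contract the exceptional curves which miss the strict transform of $C$. The result is a sandwiched singularity $X=X(C,l)$. Its graph is star-shaped, with central weight $-(n+1)$ and at most $n+1$ legs of $(-2)$-curves, so its fundamental cycle is reduced.

We use the following results of de Jong and van Straten \cite[Sections 3--5]{djvs}. The deformation space of the decorated curve $(C,l)$ maps smoothly to that of $X$, so the two have the same irreducible components. Smoothings of $X$ correspond to $\delta$-constant deformations of $C$ whose general fiber has only ordinary multiple points and has $l_j$ distinct marked points on the $j$th branch, among them all the multiple points. The incidence pattern of these points is constant on each smoothing component. In particular, a picture defines a smoothing of $X$ through the curves $y=s^Ng_j(x/s)$.

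Plamenevskaya and Starkston \cite[Section 3]{ps} showed that the projection to the $x$-axis then gives a PALF on the Milnor fiber which supports its Stein structure up to homotopy. Its fiber is a disk with $n$ holes, and its boundary open book depends only on $(C,l)$. Its vanishing cycles are given by the braid monodromy of the picture, one for each intersection point.

Suppose that a picture has $r$ intersection points $p$, with $x$-coordinates $x_p$. Its \emph{shape} is the class of $(x_p)$ modulo affine changes of $x$, which is a point of $\PP^{r-2}$. Let $I_{ij}$ be the set of the $N$ points common to the $i$th and $j$th graphs. The shape belongs to the algebraic set $T\subset\PP^{r-2}$ on which the polynomials
$$\delta_{ij}(x)=(a_i-a_j)\prod_{p\in I_{ij}}(x-x_p)$$
satisfy $\delta_{ij}+\delta_{jk}+\delta_{ki}=0$ for all $i,j,k$. The labelling of the points is ambiguous only for points which lie on the same set of graphs, and such relabellings preserve $T$.

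\begin{Lem}\label{shape}
Suppose that two pictures have the same coefficients $a_j$ and the same incidence pattern, and that their shapes are isolated points of $T$ which are not related by a relabelling. Then they lie on different smoothing components of $X$.
\end{Lem}

\begin{proof}
Suppose that they lie on the same component. Pass to a finite cover of the corresponding component for $(C,l)$. We obtain a normal irreducible germ $(B,0)$, over which the curves are graphs of holomorphic functions $G_j(x,b)$ and the intersection points have holomorphic coordinates $x_p(b)$. Then
$$G_i-G_j=u_{ij}(x,b)\prod_{p\in I_{ij}}(x-x_p(b)),\qquad u_{ij}(0,0)=a_i-a_j .$$
The shape is a meromorphic map from $B$ to $\PP^{r-2}$. By Zariski's main theorem, the fiber $\Phi$ over $0$ of the closure of its graph is connected.

A point of $\Phi$ is a limit of shapes along a sequence $b\to0$. Along this sequence we can choose $\nu\to0$ and $\lambda\to0$ so that the tuples $((x_p(b)-\nu)/\lambda)$ converge to a representative of that point. Substitute $\nu+\lambda x$ for $x$ in the identity
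$$(G_i-G_j)+(G_j-G_k)+(G_k-G_i)=0,$$
divide by $\lambda^N$, and pass to the limit. This shows that $\Phi\subset T$.

After a base change, each of the two smoothings is induced by an arc in $B$, up to a change of coordinates which is the identity for $s=0$. Such a change takes the coordinates $sx_p$ of the intersection points to $c(s)+sx_p+O(s^2)$, with $c(s)$ independent of $p$. So $\Phi$ contains both shapes, up to relabelling. This contradicts the connectedness of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $P$ be a general monic polynomial of degree $N-1$, and start with the graph $y=0$. To \emph{pin} a general point of $\C^2$ means to add the two graphs
$$y=\alpha xP(x),\qquad y=\beta(x-1)P(x)$$
which pass through it. We add the following further graphs, and pin general points on them.
\begin{itemize}
\item The graphs of general polynomials $h_1,\dots,h_{N-1}$ of degree $N$, with $N+1$ points pinned on each.
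\item The graph of $h=(x-2)^N$, with $N$ points pinned.
\item The graph of a general polynomial $u$ of degree $N$ with $u(2)=0$, with $N-1$ points pinned.
\end{itemize}
As a pinned point moves along its graph, neither $\alpha$ nor $\beta$ is constant. So for general choices the coefficients of $x^N$ are distinct, and the only tangency is that of $h$ with $y=0$ at $(2,0)$. Moreover, the only points on more than two graphs are the pinned points, the points $(0,0)$, $(1,0)$, $(2,0)$, and the points $(\rho,0)$ with $P(\rho)=0$.

For small $\varepsilon\neq0$, replace $h$ by $h_\varepsilon=h+\varepsilon\prod(x-x_p)$, where the product is over the pinned points of $h$. It has $N$ simple roots near $2$, and they are permuted cyclically as $\varepsilon$ goes once around $0$. Choose one such root $z$. Replace $u$ by the polynomial $u_z$ which has the same leading coefficient and the same pinned points, and vanishes at $z$. For fixed $\varepsilon$ we obtain $N$ pictures with the same coefficients $a_j$ and the same incidence pattern. They define smoothings of one singularity $X$.

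We claim that their shapes are isolated in $T$. A nearby point of $T$ gives nearby polynomials with the same coefficients $a_j$ and the same incidences. We normalize them so that the first is zero and the points corresponding to $(0,0)$ and $(1,0)$ are unchanged. The pinning graphs are then as above, with $P$ replaced by $P+Q$ for some $Q$ of degree at most $N-2$. The $x$-coordinate of a pinned point is determined by $\alpha x=\beta(x-1)$, so it is unchanged, while its $y$-coordinate is multiplied by $1+Q/P$. Let $\Pi_k=\prod(x-x_p)$, the product being over the pinned points of $h_k$. The leading coefficient of the polynomial through these $N+1$ points is unchanged. By Lagrange interpolation and the residue theorem,
$$0=\sum_{\Pi_k(x_p)=0}\frac{h_k(x_p)Q(x_p)}{P(x_p)\Pi_k'(x_p)}=-\sum_{P(\rho)=0}\frac{h_k(\rho)}{\Pi_k(\rho)}\cdot\frac{Q(\rho)}{P'(\rho)}\qquad(1\leq k\leq N-1).$$
The square matrix $(h_k(\rho)/\Pi_k(\rho))$ is invertible for general choices. Hence $Q=0$, and all the pinned points are unchanged. This determines the $h_k$ and $h_\varepsilon$, then the root $z$, and then $u_z$. The claim follows.

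The points $(0,0)$, $(1,0)$ and $(z,0)$ are each characterized by the set of graphs through them. So the $N$ shapes are not related by relabellings. By Lemma~\ref{shape}, the pictures lie on $N$ different smoothing components of $X$.

Finally, replace $\varepsilon$ by $\varepsilon e^{i\vartheta}$ and let $z$ vary continuously. This gives a path of pictures with constant incidence pattern which visits all $N$ of them. Along the path, the leading coefficient of $h_\varepsilon$ changes by at most $2|\varepsilon|$ and the others are fixed. So on a sufficiently large circle in the $x$-axis, each graph stays within $\frac13\min|a_i-a_j|\,|x|^N$ of the corresponding curve $y=a_jx^N$. Linear interpolation therefore identifies the boundary braids with that of $C$, continuously in $\vartheta$. It follows that the $N$ braid monodromies, and with them the $N$ ordered systems of vanishing cycles, are Hurwitz equivalent.
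\end{proof}

The components in Theorem~\ref{local} are exchanged by a loop of equisingular deformations of $X$. The surfaces in Theorem~\ref{main} have no deformations at all. This suggests a question: can two smoothing components of a \emph{taut} rational singularity give the same Stein filling relative to the boundary?

\begin{thebibliography}{99}

\bibitem{aur2} D. Auroux, \emph{Symplectic $4$-manifolds as branched coverings of $\mathbb{CP}^2$}, Invent. Math. 139 (2000), 551--602.

\bibitem{aur} D. Auroux, \emph{The canonical pencils on Horikawa surfaces}, Geom. Topol. 10 (2006), 2173--2217.

\bibitem{bhpv} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{bc} I. Bauer and F. Catanese, \emph{On rigid compact complex surfaces and manifolds}, Adv. Math. 333 (2018), 620--669.

\bibitem{bcg} I. Bauer, F. Catanese and F. Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. 199 (2015), 859--888.

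\bibitem{bay} R. \.{I}. Baykur, \emph{Planar contact $3$-manifolds with infinitely many Stein fillings}, arXiv:2607.21303.

\bibitem{bo} M. Bhupal and B. Ozbagci, \emph{Symplectic fillings of lens spaces as Lefschetz fibrations}, J. Eur. Math. Soc. 18 (2016), 1515--1535.

\bibitem{cat} F. Catanese, \emph{Canonical symplectic structures and deformations of algebraic surfaces}, Commun. Contemp. Math. 11 (2009), 481--493.

\bibitem{clw} F. Catanese, M. L\"onne and B. Wajnryb, \emph{Moduli spaces and braid monodromy types of bidouble covers of the quadric}, Geom. Topol. 15 (2011), 351--396.

\bibitem{cw} F. Catanese and B. Wajnryb, \emph{Diffeomorphism of simply connected algebraic surfaces}, J. Differential Geom. 76 (2007), 177--213.

\bibitem{ev} R. Easton and R. Vakil, \emph{Absolute Galois acts faithfully on the components of the moduli space of surfaces: a Belyi-type theorem?}, Int. Math. Res. Not. 2007, no. 20.

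\bibitem{gie} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43 (1977), 233--282.

\bibitem{gs} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{hir} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

\bibitem{djvs} T. de Jong and D. van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. 95 (1998), 451--522.

\bibitem{l} P. Lisca, \emph{On symplectic fillings of lens spaces}, Trans. Amer. Math. Soc. 360 (2008), 765--799.

\bibitem{man} M. Manetti, \emph{On the moduli space of diffeomorphic algebraic surfaces}, Invent. Math. 143 (2001), 29--76.

\bibitem{npp} A. N\'emethi and P. Popescu-Pampu, \emph{On the Milnor fibres of cyclic quotient singularities}, Proc. Lond. Math. Soc. 101 (2010), 554--588.

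\bibitem{nori} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem{par} R. Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math. 417 (1991), 191--213.

\bibitem{ppsu} H. Park, J. Park, D. Shin and G. Urz\'ua, \emph{Milnor fibers and symplectic fillings of quotient surface singularities}, Adv. Math. 329 (2018), 1156--1230.

\bibitem{ps} O. Plamenevskaya and L. Starkston, \emph{Unexpected Stein fillings, rational surface singularities and plane curve arrangements}, Geom. Topol. 27 (2023), 1083--1202.

\bibitem{rs} D. Ruberman and L. Starkston, \emph{Topological realizations of line arrangements}, Int. Math. Res. Not. 2019, no. 8, 2295--2331.

\bibitem{vak} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\end{thebibliography}

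\end{document}
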